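\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}

\title{On the general solution of the Gale--Robinson family of recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Gale--Robinson recurrences, which include the Somos recurrences of orders four to seven, have the Laurent property but are not linearizable in general. We show that in every order their solutions have finite rank, meaning that they satisfy bilinear relations of all widths and of bounded length, with conserved quantities as coefficients. We then classify all complex sequences of finite rank. Apart from those with finite support, they are built from polynomials, exponentials, a Gaussian and derivatives of a Riemann theta function. This gives the form of the solution of each Gale--Robinson recurrence, in particular of Somos-7, with no genericity assumption on the coefficients or the non-zero initial values.
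\end{abstract}

\section{Introduction}

The theory of linear recurrences rests on a classical equivalence: the Hankel matrix $(x_{m+n})_{m,n\in\Z}$ has finite rank if and only if $x_n$ is a finite sum of terms $Cn^k\lambda^n$. Some nonlinear recurrences can be brought within this theory. Heideman and Hogan \cite{HH} found a family whose solution with unit initial values obeys a linear relation. Hone and Ward \cite{HW} proved that the general solution does so too, with a conserved quantity as coefficient, and thereby solved these recurrences explicitly.

The best known recurrences with the Laurent property are not of this kind. They belong to the Gale--Robinson family \cite{Gale}
\begin{equation}\label{GR}
x_{n+N}\,x_n=\sum_{i=1}^3\alpha_i\,x_{n+p_i}\,x_{n+N-p_i},\qquad N=p_1+p_2+p_3,
\end{equation}
where the $p_i$ are positive integers. We assume that $\gcd(p_1,p_2,p_3)=1$, since otherwise (\ref{GR}) splits into independent copies of a recurrence of lower order. The triples $(1,1,2)$, $(1,2,2)$, $(1,2,3)$ and $(1,2,4)$ give Somos-4, 5, 6 and 7, and the three-term Gale--Robinson recurrences arise by setting $\alpha_3=0$. Fomin and Zelevinsky \cite{FZ} proved that
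\[
x_n\in\Z[\alpha_1,\alpha_2,\alpha_3,x_0^{\pm1},\ldots,x_{N-1}^{\pm1}]\qquad\forall n\in\Z .
\]
Any complex coefficients and non-zero initial values therefore define a sequence, even if some of its later terms vanish.

For such sequences the role of the Hankel matrix is played by
\begin{equation}\label{mats}
(x_{m+n}\,x_{m-n})_{m,n\in\Z}\qquad\text{and}\qquad(x_{m+n+1}\,x_{m-n})_{m,n\in\Z}.
\end{equation}
A sequence has \emph{finite rank} if both matrices do. Somos-4 and Somos-5 sequences have finite rank \cite{PS} and are given by elliptic sigma functions \cite{H4,H5}. Fedorov and Hone \cite{FH} solved the generic Somos-6 recurrence in terms of sigma functions of genus two. Ustinov \cite{Us} used the finite rank property to study periodicity modulo an integer. Beluhov \cite{Bel} established finite rank properties in orders six and seven, and conjectured extensions to Gale--Robinson sequences of higher order. Theta function formulae are also known for the related dimer and resistor network systems with generic weights \cite{Fock,George}.

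Our first result covers the whole family.

\begin{thm}\label{rank}
The general solution of (\ref{GR}) has finite rank. More precisely, there is an integer $R$, depending only on $p_1,p_2,p_3$, such that for all $i,j\in\Z$
\begin{equation}\label{bil}
x_{n+i}\,x_{n+j}=\sum_{\substack{r+s=i+j\\ |r-s|\le R}}K^{ij}_{rs}\,x_{n+r}\,x_{n+s}\qquad\forall n\in\Z,
\end{equation}
where the $K^{ij}_{rs}$ are rational conserved quantities. Every sequence obtained from complex coefficients and non-zero initial values has finite rank.
\end{thm}

To turn this into a solution, one needs to know what the sequences of finite rank are. This problem, and its analogue for entire functions, have been studied by Rochberg and Rubel \cite{RR}, Bykovskii \cite{Byk} and Illarionov \cite{Ill}, among others. As far as we know, for sequences it has been solved only when the ranks are small. For a symmetric $g\times g$ matrix $\Omega$ with positive definite imaginary part, let
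\[
\theta(z)=\sum_{\nu\in\Z^g}\exp\big(\pi i\,\nu^T\Omega\nu+2\pi i\,\nu^Tz\big),
\]
with $\theta=1$ when $g=0$.

\begin{thm}\label{class}
A sequence $(x_n)_{n\in\Z}$ of complex numbers has finite rank if and only if either it has finite support or, for some $g\ge0$ and $\Omega$,
\begin{equation}\label{form}
x_n=\gamma^{n^2}\sum_{j=1}^rC_j\,n^{k_j}\lambda_j^n\,(\partial^{\beta_j}\theta)(z_j+nv)\qquad\forall n\in\Z .
\end{equation}
Here $\gamma,\lambda_j\in\C^*$, $C_j\in\C$, $v,z_j\in\C^g$, the $k_j$ are non-negative integers and the $\beta_j$ are multi-indices.
\end{thm}

The case $g=0$, $\gamma=1$ is that of linear recurrences, and contains the Heideman--Hogan sequences.

Both proofs build on classical ideas. For Theorem \ref{rank} we use the correspondence between commuting operators, curves and tau functions due to Krichever, Mumford and Sato (see \cite{SW}), together with the mechanism that makes spaces of $SL_2$ conformal blocks finite-dimensional (see \cite{BL}). The spectral curve is allowed to be singular, reducible or non-reduced. For Theorem \ref{class} we follow Weil in recovering an algebraic group from an addition law. The closest precedent is Barsotti's theory of theta types \cite{Bar}, which treats formal power series. For sequences there are no derivatives to work with, and zeros have to be allowed for.

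The two theorems are proved in sections 2 and 3, which are independent of each other. Section 4 contains the general solution and two arithmetic corollaries, and section 5 some conclusions.

\section{Proof of the finite rank property}

Let $k=\C(c_{12},c_{23},c_{31},x_0,\ldots,x_{N-1})$ be a field of rational functions, and put $c_{ji}=-c_{ij}$ and $\alpha_i=\prod_{j\ne i}c_{ij}$. The $\alpha_i$ are algebraically independent, so (\ref{GR}) defines the general solution $x_n\in k$. No $x_n$ is zero, because (\ref{GR}) is subtraction-free in both directions. All vector spaces in this section are over $k$ unless stated otherwise.

For $u\in\Z^3$ put $\tau(u)=x_{p_1u_1+p_2u_2+p_3u_3}$. This function is periodic under the rank two lattice $\Lambda=\{u:\sum p_iu_i=0\}$, and it solves Miwa's equation \cite{Miwa}. The associated linear problem (cf.\ \cite{NS}) is
\begin{equation}\label{lin}
\psi(u+e_i+e_j)-\psi(u)=a_{ij}(u)\big(\psi(u+e_i)-\psi(u+e_j)\big),\qquad i\ne j,
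\end{equation}
where
\[
a_{ij}(u)=c_{ij}\,\frac{\tau(u+e_i)\,\tau(u+e_j)}{\tau(u)\,\tau(u+e_i+e_j)}.
\]
Let $V$ be the vector space generated by symbols $\psi(u)$, $u\in\Z^3$, subject to (\ref{lin}). For a box $B=\prod_i[l_i,r_i]\subset\Z^3$, let $V_B$ be the span of the $\psi(u)$ with $u\in B$.

\begin{lem}\label{box}
The dimension of $V_B$ is $1+\sum_i(r_i-l_i)$. If $B'$ is obtained from $B$ by adding a layer to one face, then the line $V_{B'}/V_B$ is spanned by the class of any $\psi(u)$ with $u$ in the new layer.
\end{lem}

\begin{proof}
Put $\Delta=a_{12}a_{23}+a_{23}a_{31}+a_{31}a_{12}$. The recurrence (\ref{GR}) says that $a_{ij}(u+e_l)=-a_{ij}(u)/\Delta(u)$ whenever $i,j,l$ are distinct. Choose scalar values for $\psi(u)$ and $\psi_i=\psi(u+e_i)$, and use (\ref{lin}) on the faces of the unit cube at $u$. The three faces containing $u+e_1+e_2+e_3$ all give the same value
\[
\Delta^{-1}\big(a_{31}a_{12}\,\psi_1+a_{12}a_{23}\,\psi_2+a_{23}a_{31}\,\psi_3\big)
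\]
there. So the scalar solutions on a cube form a space of dimension four.

On any square, three values determine the fourth. A solution on the cube is therefore determined by its restriction to one face and one further vertex, and by dimensions these data are arbitrary. Working cube by cube, a solution on $B$ extends uniquely to $B'$ with a prescribed value at any one vertex of the new layer. In particular it extends to $\Z^3$. Hence $V_B$ is dual to the space of solutions on $B$, and the lemma follows.
\end{proof}

Let $V_i^+(l)$ and $V_i^-(l)$ be the spans of the $\psi(u)$ with $u_i\le l$ and $u_i\ge l$ respectively. By Lemma \ref{box}, the successive quotients in each of these six filtrations are lines, and $\psi(u)$ has a non-zero class in the line of level $u_i$. Define
\[
E_i^\pm=\varprojlim_{l}\,V/V_i^\pm(l),\qquad E=\bigoplus_{i,\pm}E_i^\pm ,
\]
and map $V$ diagonally to $E$. Let $L_u\subset E$ be the direct sum of the closures of the six subspaces $V_i^\pm(u_i)$. Since constants solve (\ref{lin}), there is a linear form on $V$ equal to $1$ on every $\psi(u)$. Let $W$ be its kernel.

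\begin{lem}\label{compl}
The map $V\to E$ is injective, and $E=W\oplus L_u$ for every $u\in\Z^3$.
\end{lem}

\begin{proof}
Let $B$ be a box containing $u$. By Lemma \ref{box}, intersecting $V_B$ with one of the $V_i^\pm(u_i)$ cuts the box off at $u_i$. Doing this six times shows that $V_B\to E/L_u$ has kernel $k\psi(u)$. Its image lies in the sum of the six filtration quotients between $u$ and the faces of $B$, and by dimensions it equals that sum. Letting $B$ grow, we see that $V\to E/L_u$ is surjective with kernel $k\psi(u)$. Finally, $\psi(u)$ has non-zero image in $E$, and $V=W\oplus k\psi(u)$.
\end{proof}

We need the leading coefficients in the first direction. Reducing (\ref{lin}) modulo $V_1^+(u_1)$ and modulo $V_1^-(u_1+1)$ gives, for $j=2,3$,
\[
\psi(u+e_1+e_j)\equiv a_{1j}(u)\,\psi(u+e_1),\qquad \psi(u+e_j)\equiv a_{1j}(u)^{-1}\psi(u)
\]
respectively. So the lines of level $l$ in $E_1^\pm$ have basis vectors $\epsilon_l^\pm$ such that the leading terms of $\psi(u)$ are
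\begin{equation}\label{lead}
\big(c_{12}^{u_2}c_{13}^{u_3}\big)^{\pm1}\,\frac{\tau(u\mp e_1)}{\tau(u)}\;\epsilon^\pm_{u_1}.
\end{equation}

The lattice $\Lambda$ acts on $V$ by $\psi(u)\mapsto\psi(u+\lambda)$. This action preserves $W$ and shifts the filtrations, so it extends to $E$. Choose independent $\zeta,\eta\in\Lambda$ with all $\zeta_i\ne0$ and $d=\zeta_1>0$, and call the corresponding operators $z$ and $w$. For each $i$, the operator $z$ is topologically nilpotent on one of the spaces $E_i^\pm$, and $z^{-1}$ is on the other. Thus $E=E_0\oplus E_\infty$ is a finite module over
\[
\K=k((z))\times k((z^{-1})).
\]
Write $L=L_{(0,0,0)}=L^0\oplus L^\infty$ accordingly, and put $s=(1,z)\in\K$.

Define an automorphism $b$ of $E$ to be $(c_{12}^{\zeta_2}c_{13}^{\zeta_3})^{\mp1}z$ on $E_1^\pm$ and the identity on the other four summands. By (\ref{lead}),
\begin{equation}\label{bact}
bL_u=L_{u+de_1},\qquad b\,\epsilon_l^\pm=\epsilon_{l+d}^\pm .
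\end{equation}
Let $\cA=k[z^{\pm1},w]\subset\operatorname{End}W$ and $\hat\cA=\cA\otimes_{k[z^{\pm1}]}\K$. A \emph{lattice} in $E$ will mean a $k$-subspace lying between two subspaces of the form $z^iL^0\oplus z^jL^\infty$, and similarly in $E\oplus E$.

\begin{lem}\label{bound}
The ring $\hat\cA$ acts faithfully on $E$ and contains $b^{\pm1}$. Given lattices $L',L''\subset E$, there are matrices $h_n\in SL_2(\cA)$, $n\in\Z$, such that all the lattices $h_n(b^nL'\oplus b^{-n}L'')$ lie between two fixed lattices of $E\oplus E$.
\end{lem}

\begin{proof}
Let $U=W\cap sL$. By Lemma \ref{compl}, $U$ maps isomorphically to $zL^\infty/L^\infty$, and $z^{-1}U$ to $z^{-1}L^0/L^0$. It follows that $\bigoplus_jz^jU\to E/L$ is bijective. Hence $W$ is a free $k[z^{\pm1}]$-module on a basis of $U$, and $W\otimes\K=E$ by Nakayama's lemma. So $\cA$ is finite over $k[z^{\pm1}]$ and $\hat\cA$ acts faithfully.

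The operator $w^{\zeta_i}z^{-\eta_i}$ and its inverse preserve the filtration of $E_i^\pm$. The eigenvalues of $w$ on this summand therefore have valuation $\eta_i/\zeta_i$ times that of $z$. These three ratios are distinct, so the projectors onto the six summands are polynomials in $w$ over $\K$. Thus $b\in\hat\cA^\times$.

Let $\hat\cO$ be the subring of $\hat\cA$ that preserves $L$. Gluing $\cA$ to $\hat\cO$ at $z=0,\infty$ gives a vector bundle of algebras on $\mathbb P^1$, that is, a projective curve $\mathcal C$ with a finite flat map $\pi:\mathcal C\to\mathbb P^1$. The modules $b^ns^j\hat\cO$ define line bundles $\cN^n(j)=\cN^n\otimes\pi^*\cO(j)$, with
\[
H^0(\mathcal C,\cN^n(j))=\cA\cap b^ns^j\hat\cO .
\]
A section of $\cN^n(-1)$ maps $U$ into $W\cap b^nL=0$, so it is zero. Therefore $\pi_*\cN^n$ is a sum of line bundles of non-positive degree. Its total degree is an affine function of $n\in\Z$ that is bounded above, so it is constant. The degrees of the summands are then bounded below. Hence there is $j\ge0$ such that $\cN^n(j)$ is globally generated and $H^1(\cN^n(j))=0$ for all $n$.

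Choose sections $f_1,f_2$ of $\cN^{-n}(j)$ with no common zero. They give an exact sequence
\[
0\to\cN^{2n}(j)\to\cN^n(2j)^{\oplus2}\to\cO_{\mathcal C}(3j)\to0,
\]
so there are sections $f_3,f_4$ of $\cN^n(2j)$ with $f_1f_4-f_2f_3=1$ in $\cA$. Put
\[
h_n=\begin{pmatrix}f_1&f_3\\ f_2&f_4\end{pmatrix}.
\]
The columns of $h_n$ have entries in $b^{-n}s^{2j}\hat\cO$ and $b^ns^{2j}\hat\cO$ respectively, which gives the upper bound. The rows of $h_n^{-1}$ have entries in $b^ns^{2j}\hat\cO$ and $b^{-n}s^{2j}\hat\cO$, which gives the lower bound.
\end{proof}

To convert this bound into a statement about $\tau$, we use the semi-infinite wedge space $\Phi(E)$, on which the vectors of $E$ act by exterior multiplication. Its standard properties are as follows (see \cite{ADK}).
\begin{enumerate}
\item[(W1)] Each lattice $L'$ determines a line $|L'\rangle\subset\Phi(E)$. If $L_-\subset L'\subset L_+$ are lattices, then $|L'\rangle=\det(L'/L_-)\wedge|L_-\rangle$ lies in the finite-dimensional space $\bigwedge(L_+/L_-)\wedge|L_-\rangle$.
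\item[(W2)] A $\K$-linear automorphism $h$ of $E$ lifts to an operator $\hat h$, defined up to a scalar, with $\hat h|L'\rangle=|hL'\rangle$ and $\hat h(e\wedge v)=he\wedge\hat hv$. The lifts form a projective representation.
\item[(W3)] The subspace $W$ determines, up to a scalar, a linear form $\langle W|$ on $\Phi(E)$. It kills $W\wedge\Phi(E)$, and it is non-zero on $|L'\rangle$ exactly when $E=W\oplus L'$. If $hW=W$, then $\langle W|\hat h$ is a non-zero multiple of $\langle W|$.
\item[(W4)] We have $\Phi(E\oplus E)=\Phi(E)\otimes\Phi(E)$, compatibly with the above.
\end{enumerate}
Fix a lift $\hat b$, and put $M=p_1d$.

\begin{lem}\label{tau}
For each $r\in\Z$ there are a lattice $L'$, a vector $v\in|L'\rangle$ and $C\in k^*$ such that $\langle W|\hat b^mv\rangle=C^m\,x_{r+Mm}^2$ for all $m\in\Z$.
\end{lem}

\begin{proof}
Choose $u$ with $\sum p_iu_i=r$, and write $\tau_j=\tau(u+je_1)$ and $L_j=L_{u+je_1}$. Modulo $L_j\cap L_{j+1}$, the lattices $L_j$ and $L_{j+1}$ are spanned by $\epsilon^-=\epsilon^-_{u_1+j}$ and $\epsilon^+=\epsilon^+_{u_1+j+1}$ respectively. Starting from a non-zero $v_0\in|L_0\rangle$, define $v_j\in|L_j\rangle$ for all $j$ by the rule
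\[
v_j=\epsilon^-\wedge v',\qquad v_{j+1}=\epsilon^+\wedge v',\qquad v'\in|L_j\cap L_{j+1}\rangle .
\]
By (\ref{bact}) and (W2), $\hat bv_j=C_1v_{j+d}$ with $C_1$ independent of $j$.

The vector $\psi(u+(j+1)e_1)-\psi(u+je_1)$ lies in $W$. By (\ref{lead}), it is congruent modulo $L_j\cap L_{j+1}$ to
\[
C_2\,\frac{\tau_j}{\tau_{j+1}}\,\epsilon^+-C_2^{-1}\,\frac{\tau_{j+1}}{\tau_j}\,\epsilon^-,\qquad C_2=c_{12}^{u_2}c_{13}^{u_3}.
\]
So (W3) gives $\langle W|v_{j+1}\rangle=C_2^{-2}(\tau_{j+1}/\tau_j)^2\langle W|v_j\rangle$. Since $\langle W|v_0\rangle\ne0$ by Lemma \ref{compl}, a suitable multiple $v$ of $v_0$ has the required property.
\end{proof}

\begin{propn}\label{squares}
For all $r,r'\in\Z$, the matrix $\big(x^2_{r+M(m+n)}\,x^2_{r'+M(m-n)}\big)_{m,n\in\Z}$ has finite rank over $k$.
\end{propn}

\begin{proof}
Take $v\in|L'\rangle$ and $v'\in|L''\rangle$ from Lemma \ref{tau} for $r$ and $r'$, and put $\mathbf B=\hat b\otimes\hat b$. Up to non-zero factors depending only on $m$ or only on $n$, the matrix entries are
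\[
\langle W\oplus W|\,\mathbf B^m\,y_n\rangle,\qquad y_n=\hat b^nv\otimes\hat b^{-n}v' .
\]
Every $h\in SL_2(\hat\cA)$ commutes with $b\oplus b$, so $\mathbf B\hat h\mathbf B^{-1}=\chi(h)\hat h$ for a character $\chi$ of $SL_2(\hat\cA)$. The ring $\hat\cA$ is a finite product of local $\Q$-algebras, so this group is generated by elementary matrices, and these are commutators. Hence $\chi=1$.

The matrix $h_n$ of Lemma \ref{bound} preserves $W\oplus W$. So, up to a factor depending only on $n$, the entry equals
\[
\langle W\oplus W|\,\hat h_n\mathbf B^my_n\rangle=\langle W\oplus W|\,\mathbf B^m\,\hat h_ny_n\rangle .
\]
By Lemma \ref{bound} and (W1), the vectors $\hat h_ny_n$ all lie in one finite-dimensional space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
Let $\sigma$ be the automorphism of $k$ that fixes the $c_{ij}$ and sends $x_n$ to $x_{n+1}$, and let $k_0$ be the fixed field of $\sigma^M$. We use Casorati's criterion: elements $f_i\in k$ are linearly independent over $k_0$ if and only if the sequences $(\sigma^{Mm}f_i)_{m\in\Z}$ are linearly independent over $k$. By Proposition \ref{squares}, the squares of the elements $x_{r+Mn}x_{r'-Mn}$, $n\in\Z$, span a finite-dimensional space over $k_0$.

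Take a normal projective variety over $k_0$ with function field $k$. On it these squares have poles bounded by a fixed divisor, and hence so do the elements themselves. They therefore span a finite-dimensional space over $k_0$ as well.

For fixed $c\in\Z$, the products $x_ix_{c-i}$ fall into $M$ such families, and $k_0$ is finite over the fixed field of $\sigma$. So these products span a finite-dimensional space over the field of conserved quantities. Taking $c=0,1$ and applying powers of $\sigma$ gives (\ref{bil}), and shows that the matrices (\ref{mats}) have finite rank. Casorati's criterion, applied in $\Q(\alpha_1,\alpha_2,\alpha_3,x_0,\ldots,x_{N-1})$, shows that the coefficients can be chosen in that field.

Finally, all minors of (\ref{mats}) of some fixed size are zero as Laurent polynomials. They remain zero under any specialization.
\end{proof}

\section{Proof of the classification}

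A sequence with finite support clearly has finite rank. For (\ref{form}), recall the addition formula
\begin{equation}\label{add}
\theta(z+y)\,\theta(z-y)=\sum_{\varepsilon\in\{0,1\}^g}\theta_\varepsilon(z)\,\theta_\varepsilon(y),
\end{equation}
where the $\theta_\varepsilon$ are the theta functions of second order. Differentiating it shows that $(\partial^\beta\theta)(z+y)\,(\partial^{\beta'}\theta)(z-y)$ is a finite sum of products of a function of $z$ and a function of $y$. The remaining factors in (\ref{form}) separate in the same way, so (\ref{form}) has finite rank.

From now on, let $(x_n)$ be a complex sequence of finite rank and infinite support. Grade the polynomial ring $\C[X_i:i\in\Z]$ by the weight $\wt X_i=(1,i)$, and write $f(m)$ for the value of $f$ at $X_i=x_{m+i}$. Let $S$ be the quotient by the homogeneous polynomials $f$ with $f(m)=0$ for all $m$. The shift $\sigma X_i=X_{i+1}$ acts on $S$. The hypothesis means that, for some $R$ and all $i,j$,
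\begin{equation}\label{rel}
X_iX_j\in\operatorname{span}_\C\{X_rX_s:\ r+s=i+j,\ |r-s|\le R\}.
\end{equation}

\begin{lem}\label{prime}
Each weight space of $S$ is finite-dimensional, and each ring $S[X_i^{-1}]$ is finitely generated. There are a homogeneous prime ideal $\fp$ and an integer $M\ge1$ with $\sigma^M\fp=\fp$, such that a homogeneous $f$ lies in $\fp$ if and only if $f(Mm)=0$ for all $m$. The same holds with $M$ replaced by any positive multiple.
\end{lem}

\begin{proof}
Applying (\ref{rel}) to a pair of factors with $|i-j|>R$ lowers the sum of the squares of the indices in a monomial. So $S$ is spanned by monomials whose indices differ by at most $R$, and there are finitely many of these in each weight. Applying (\ref{rel}) to $X_0X_n$ shows by induction that $S[X_0^{-1}]$ is generated by $X_0^{-1}$ and the $X_i$ with $|i|\le R$.

Let $\fp$ be a minimal prime contained in the kernel of $f\mapsto f(0)$. It is homogeneous, being minimal. For each of the infinitely many $i$ with $x_i\ne0$, the minimal prime $\sigma^{-i}\fp$ does not contain $X_0$. Since $S[X_0^{-1}]$ is Noetherian, there are only finitely many such primes. Hence $\sigma^M\fp=\fp$ for some $M\ge 1$.

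For any such $M$, let $\mathfrak q$ be generated by the homogeneous $f$ with $f(Mm)=0$ for all $m$. Then $\fp\subset\mathfrak q$, and $\prod_{i=0}^{M-1}\sigma^i\mathfrak q=0$. So $\sigma^i\fp\subset\sigma^i\mathfrak q\subset\fp$ for some $i$. By minimality these inclusions are equalities, whence $\mathfrak q=\fp$.
\end{proof}

Put $D=S/\fp$ and $\varphi=\sigma^M$, and let $I$ be the set of $i$ with $X_i\ne0$ in $D$. This is a non-empty union of residue classes modulo $M$, and $x_i=0$ for $i\notin I$. Let $F$ be the field of quotients of elements of $D$ of equal weight. It is finitely generated over $\C$ by Lemma \ref{prime}, and $\varphi$ acts on it.

We use Weil's regularization theorem in the following form \cite{Weil,HZ}. If the iterates of a birational self-map of a projective variety have bounded degree, then the map is birationally conjugate to an automorphism of a projective variety, some positive power of which lies in the identity component of the automorphism group.

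\begin{propn}\label{group}
After replacing $M$ by a multiple, there are a connected commutative algebraic group $G$ and a point $P\in G$, generating a Zariski dense subgroup, such that $F=\C(G)$ and $\varphi$ acts as translation by $P$.
\end{propn}

\begin{proof}
Choose $f_0,\ldots,f_l\in D$ of a common weight $(d,c)$ such that the ratios $f_j/f_0$ generate $F$. They define a projective model of $F$. Fix $i\in I$. On this model the map $\varphi^t$ is given by the elements
\[
X_{i-Mdt}\,\varphi^tf_j,\qquad 0\le j\le l,
\]
whose weight $(d+1,c+i)$ does not depend on $t$. All the iterates are thus defined by subsystems of one finite-dimensional linear system, so their degrees are bounded. By Weil's theorem, after increasing $M$, the map $\varphi$ generates a dense subgroup of a connected commutative algebraic group $G$ that acts faithfully on a model of $F$.

Suppose that $f/f'\in F$ is fixed by $\varphi$, and choose $m$ with $f'(Mm)\ne0$. Evaluating $f'\,\varphi^tf=f\,\varphi^tf'$ at $Mm$ for every $t$ shows that $f$ is a constant multiple of $f'$ in $D$. So $G$ has no non-constant rational invariants, and by Rosenlicht's theorem \cite{Ros} it has a dense orbit. As $G$ is commutative and acts faithfully, this orbit is isomorphic to $G$.
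\end{proof}

Let $\mathbb L\subset\Z^2$ be the group generated by the weights $\wt X_i$, $i\in I$. It is already generated by those with $i$ in any interval of length $2M$. By a \emph{balanced monomial} we mean a Laurent monomial $Y=\prod_{i\in I}X_i^{e_i}$ of weight zero. It defines a rational function on $G$.

\begin{propn}\label{div}
There are effective divisors $D_i$ on $G$, for $i\in I$, such that $D_{i+M}$ is the translate $D_i-P$ and $\operatorname{div}Y=\sum e_iD_i$ for every balanced monomial $Y$.
\end{propn}

\begin{proof}
Let $\Gamma$ be a prime divisor on $G$. Extend $\ord_\Gamma$ from $F$ to a valuation on the homogeneous elements of $D$, by choosing monomials of order zero whose weights form a basis of $\mathbb L$. The extension is unique up to adding a homomorphism $\mathbb L\to\Z$ applied to the weight. Put $u_i=\ord_\Gamma X_i$.

The translates $\Gamma+tP$ are distinct, because no non-zero multiple of $P$ lies in a proper closed subgroup. So for each balanced monomial $Y$ the order $\ord_\Gamma\varphi^tY=\ord_{\Gamma+tP}Y$ is zero for large $|t|$. Apply this to a finite set $\mathcal Y$ of generators for the balanced monomials with indices in $[0,3M)$. For large $|t|$, it shows that $u_i$ is a linear function of $\wt X_i$ on the interval $[tM,(t+3)M)$. Consecutive intervals overlap in length $2M$, so this linear function is eventually independent of $t$ in each direction. We can therefore normalize so that
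\[
u_i=0\quad(i\ll0),\qquad u_i=\alpha+\beta i\quad(i\gg0).
\]

By (\ref{rel}), $u_i+u_j$ is at least the minimum of $u_r+u_s$ over the $r,s\in I$ with $r+s=i+j$ and $|r-s|\le R$. Taking $j\ll0$ and then $j\gg0$ gives
\[
u_i\ge0\quad\text{and}\quad u_i\ge\alpha+\beta i\qquad\forall i\in I.
\]
The products $X_{i+tM}X_{i-tM}$ lie in a finite-dimensional space, on which a valuation takes finitely many values. Hence $\beta=0$. The first inequality for $i\gg0$ and the second for $i\ll0$ now give $\alpha=0$.

Thus the normalized orders $u_i(\Gamma)$ are non-negative, and they vanish for large $|i|$. The normalization is unique, so $u_{i+M}(\Gamma)=u_i(\Gamma+P)$. All the $u_i(\Gamma)$ are zero unless some $\Gamma+tP$ occurs in the divisor of an element of $\mathcal Y$. It follows that $D_i=\sum_\Gamma u_i(\Gamma)\,\Gamma$ is a finite sum, and it has the stated properties.
\end{proof}

It remains to describe effective divisors on $G$ analytically. The group $G$ is an extension of an abelian variety $A=\mathfrak a/\Pi$ by a product $G_{\rm aff}$ of multiplicative and additive groups. Moreover, $\operatorname{Pic}A\to\operatorname{Pic}G$ is surjective with kernel in $\operatorname{Pic}^0A$, since the $\mathbb G_m$-extensions of $A$ are given by elements of $\operatorname{Pic}^0A$ \cite{Serre}. Every line bundle on $A$ is an Appell--Humbert bundle $\mathcal L(H,\chi)$, with factor of automorphy
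\[
J_\omega(z)=\chi(\omega)\exp\big(\pi H(z,\omega)+\tfrac\pi2H(\omega,\omega)\big),\qquad\omega\in\Pi
\]
(see \cite{BiL}). Let $\fg$ be the Lie algebra of $G$, and let $\mathcal E$ be the group of exponentials of affine functions on $\fg$. A non-zero algebraic section of the pullback of $\mathcal L(H,\chi)$ to $G$ is represented by an entire function on $\fg$. We call the product of such a function with an element of $\mathcal E$ a \emph{theta function of type $H$}. Types add under multiplication and are unchanged by translation.

\begin{lem}\label{theta}
\begin{enumerate}
\item[(i)] Every effective divisor on $G$ is the divisor of a theta function. Two theta functions with the same divisor have the same type, and their ratio lies in $\mathcal E$.
\item[(ii)] For each $H$ there are $g$, $\Omega$, a linear map $\rho:\fg\to\C^g$ and a quadratic form $Q$ on $\fg$ such that every theta function of type $H$ is a finite sum of functions
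\[
e^{Q(z)+\ell(z)}\,q(z)\,(\partial^\beta\theta)(\rho z+c),
\]
with $\ell$ linear, $q$ polynomial and $c\in\C^g$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Existence and equality of types follow from the description of $\operatorname{Pic}G$. Up to an element of $\mathcal E$, the ratio is a nowhere vanishing section $f$ of the pullback of some $\mathcal L(0,\chi)$. Then $f(z+z')f(0)/(f(z)f(z'))$ is an invertible regular function on $G\times G$, equal to $1$ on both axes. By Rosenlicht's description of the units on a product \cite{Ros2}, it is identically $1$. Hence $f\in\mathcal E$.

(ii) Split $\fg=\mathfrak a\oplus\operatorname{Lie}G_{\rm aff}$ as a vector space, and let $f(z,y)$ represent a section. The group $G_{\rm aff}$ acts algebraically on sections, so the translates of $f$ in $y$ span a finite-dimensional space. Thus $f=\sum_j E_j(y)f_j(z)$ with linearly independent exponential polynomials $E_j$. Each $\omega\in\Pi$ lifts to a period of $G$. Consequently the span of the $f_j$ is preserved by the commuting operators
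\[
(T_\omega h)(z)=J_\omega(z)^{-1}h(z+\omega).
\]
It suffices to treat a generalized eigenfunction $h$ in this span. After multiplying $h$ by an element of $\mathcal E$ and changing $\chi$, we may assume that all the eigenvalues are $1$. Then $T_\omega h$ is a polynomial in $\omega$, and $|h(z)|e^{-\pi H(z,z)/2}$ has polynomial growth.

By Liouville's theorem, $H$ is positive semidefinite, and $h$ is a polynomial of bounded degree along the cosets of $\ker H$. The coefficients of this polynomial again span a finite-dimensional invariant space, now for the abelian variety with Lie algebra $\mathfrak a/\ker H$. So we may assume that $H$ is positive definite.

If $Z$ is multiplication by a coordinate, or a partial derivative, then $T_\omega Z=(Z+\ell_Z(\omega))T_\omega$. The forms $\ell_Z$ are the coordinates of $\omega$ and the forms $\pi H(e,\omega)$, $e\in\mathfrak a$, so they span $\operatorname{Hom}(\Pi,\C)$. For a section $\vartheta$ of $\mathcal L(H,\chi)$, the polynomial $T_\omega(Z_1\cdots Z_l\vartheta)$ has top-degree part $\ell_{Z_1}(\omega)\cdots\ell_{Z_l}(\omega)\,\vartheta$. The top-degree part of $T_\omega h$ has $T$-invariant coefficients, which are sections of $\mathcal L(H,\chi)$. By induction on the degree, $h$ is therefore a sum of functions $Z_1\cdots Z_l\vartheta$.

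Finally, each $\vartheta$ is a linear combination of functions $e^{Q+\ell}\,\theta(\rho z+c)$, where $Q$, $\rho$ and $\Omega$ depend only on $H$ \cite[Chapter 3]{BiL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Choose $\xi\in\fg$ with $\exp\xi=P$. Choose theta functions $\Theta_i$ with divisors $D_i$, in such a way that $\Theta_{i+M}(z)=\Theta_i(z+\xi)$. By Proposition \ref{div} and Lemma \ref{theta}(i), for every balanced monomial $Y=\prod X_i^{e_i}$ the types satisfy $\sum e_iH_i=0$, and $Y/\prod\Theta_i^{e_i}\in\mathcal E$. The monomial $(X_i/X_j)^M(X_j/X_{j+M})^{i-j}$ shows that all the $\Theta_i$ have the same type.

The group $\mathcal E$ is divisible, so the homomorphism $Y\mapsto Y/\prod\Theta_i^{e_i}$ extends to all Laurent monomials. Hence there are $\varepsilon_i\in\mathcal E$ such that
\begin{equation}\label{match}
Y=\prod_i(\varepsilon_i\Theta_i)^{e_i}\qquad\text{for all balanced }Y.
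\end{equation}
Since $(\varphi Y)(z)=Y(z+\xi)$, the ratios $\varepsilon_{i+M}(z)/\varepsilon_i(z+\xi)$ give the value $1$ on every balanced monomial. Using divisibility again, we find $\mu,\nu\in\mathcal E$ with
\begin{equation}\label{eps}
\varepsilon_{i+M}(z)=\mu(z)\,\nu(z)^i\,\varepsilon_i(z+\xi)\qquad\forall i\in I.
\end{equation}

We claim that $\nu$ is constant. Let $\ell$ be the linear part of $\log\nu$. By (\ref{match}) and (\ref{eps}),
\[
\Theta_i(z)^2\,\frac{X_{i+tM}X_{i-tM}}{X_i^2}=C_t\,e^{Mt^2\ell(z)}\,\Theta_i(z+t\xi)\,\Theta_i(z-t\xi),\qquad C_t\in\C^*.
\]
As $t$ varies, the left-hand side stays in a finite-dimensional space, by Lemma \ref{prime}. So does the product $\Theta_i(z+t\xi)\Theta_i(z-t\xi)$, by Lemma \ref{theta}(ii) and (\ref{add}). Rescale these two functions so that both converge to non-zero limits along a sequence $t\to\infty$. At a point where neither limit vanishes, the logarithmic derivative of their quotient stays bounded. But this derivative is $Mt^2\ell$, so $\ell=0$.

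We now return to the sequence itself. Let $h$ be the product of the $X_i$ with $i\in I\cap[0,2M)$, and let $D^\circ$ be the part of weight zero in $D[h^{-1}]$. This is a finitely generated algebra with fraction field $F$. So for some non-zero $f\in D^\circ$, the variety $\operatorname{Spec}D^\circ[f^{-1}]$ is an open subset of $G$ that avoids the divisors $D_i$ with $i\in I\cap[0,2M)$. By Lemma \ref{prime} there is an $m$ with $h(Mm)f(Mm)\ne0$, and evaluation at $Mm$ defines a point $\exp z_0$ of this open set.

Each $X_i$ with $i\in I$ becomes a balanced monomial in $D^\circ$ after multiplication by a Laurent monomial in the factors of $h$. Evaluating (\ref{match}) at $z_0$ therefore shows that $x_{Mm+i}$ and $\varepsilon_i(z_0)\Theta_i(z_0)$ differ by a character of $\wt X_i$. In other words, for some $C,\lambda\in\C^*$,
\begin{equation}\label{orbit}
x_{Mm+i+Mt}=C\lambda^{i+Mt}\,\varepsilon_{i+Mt}(z_0)\,\Theta_i(z_0+t\xi)\qquad\forall i\in I,\ t\in\Z .
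\end{equation}
Since $\nu$ is constant, iterating (\ref{eps}) shows that $\varepsilon_{i+Mt}(z_0)$ is $\kappa^{t^2}$ times a geometric sequence in $t$, with $\kappa$ independent of $i$.

Now insert Lemma \ref{theta}(ii) into (\ref{orbit}). On each residue class modulo $M$ we obtain an expression of the form (\ref{form}), with $v=\rho\xi/M$ and with the same $\gamma$ and $\Omega$ for all the classes. The indicator function of a residue class is a linear combination of exponentials, so these expressions combine into a single one.
\end{proof}

\section{General solution and other corollaries}

Theorems \ref{rank} and \ref{class} together give the result announced in the title.

\begin{cor}\label{gen}
Let $(x_n)$ be the solution of (\ref{GR}) determined by any complex $\alpha_1,\alpha_2,\alpha_3$ and non-zero $x_0,\ldots,x_{N-1}$. Then either only finitely many of its terms are non-zero, or it is given by (\ref{form}).
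\end{cor}

The next corollary extends the Skolem--Mahler--Lech theorem from linear recurrences to all sequences of finite rank, and so to all Gale--Robinson sequences.

\begin{cor}
If a complex sequence has finite rank and infinite support, then $\{n\in\Z:x_n=0\}$ is the union of a finite set and finitely many residue classes.
\end{cor}

\begin{proof}
The sequence vanishes on the residue classes outside $I$. On a class in $I$, equation (\ref{orbit}) shows that the zeros correspond to the $t$ with $\exp z_0+tP\in D_i$. Cutkosky and Srinivas \cite{CS} proved that if $P$ generates a dense subgroup of a connected commutative algebraic group in characteristic zero, then every infinite set of multiples of $P$ is dense. So there are only finitely many such $t$.
\end{proof}

Within the class of finite rank, linearizability can be detected from the growth of a single integer sequence.

\begin{cor}
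Let $(x_n)_{n\in\Z}$ be a sequence of integers with finite rank and infinite support. It satisfies a linear recurrence with constant coefficients if and only if $|x_n|\le C^{|n|+1}$ for some $C$ and all $n$.
\end{cor}

\begin{proof}
The bound is clearly necessary, so assume that it holds. The group $G$ and the points $P$ and $\exp z_0$ can be constructed over $\overline\Q$. Let $f_j/f_0$ be the generators of $F$ used in Proposition \ref{group}. For all $t$ such that $\exp z_0+tP$ lies in a suitable dense open subset of $G$, their values at this point are $f_j(Mm+Mt)/f_0(Mm+Mt)$, which have logarithmic height $O(|t|)$. After shrinking the open set, the image of the point in $A$ also has height $O(|t|)$.

If $A\ne0$, this applies to infinitely many $t$. The N\'eron--Tate height is quadratic, so the image of $P$ in $A$ is a torsion point, contradicting density. Hence $A=0$, and $x_n=\gamma^{n^2}y_n$ where $(y_n)$ satisfies a linear recurrence of some order $l$.

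For any absolute value on the field $\C$, the maximum of $|y_{n+1}|,\ldots,|y_{n+l}|$ decays at most exponentially in $|n|$, while $|x_n|$ grows at most exponentially. So $|\gamma|\le1$ for every absolute value, and by Kronecker's theorem $\gamma$ is a root of unity. Then $\gamma^{n^2}$ is periodic, and $(x_n)$ satisfies a linear recurrence.
\end{proof}

\section{Conclusions}

The linear relation with a conserved coefficient that solves the Heideman--Hogan recurrences has a counterpart for the whole Gale--Robinson family, namely the system of bilinear relations (\ref{bil}). These relations force the solution to be of the form (\ref{form}), just as a linear relation forces it to be an exponential polynomial. Because finite rank is preserved under specialization, degenerate coefficients and initial values need no separate treatment.

The proof does not give the exact ranks of the matrices (\ref{mats}), so the sharper conjectures of \cite{Bel} are not settled here. Nor does it express the parameters in (\ref{form}) explicitly in terms of the initial values. By analogy with \cite{FH,George}, one expects the abelian variety to be isogenous to a Prym variety of the spectral curve when the data are generic. It would also be interesting to know which other recurrences with the Laurent property and quadratic degree growth have solutions of finite rank, since Theorem \ref{class} would apply to each of them.

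\end{document}
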